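\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}

\DeclareMathOperator*{\slim}{s-lim}
\DeclareMathOperator*{\rmax}{rmax}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\var}{var}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\del}{\partial}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\bD}{\mathbf{D}}
\newcommand{\bK}{\mathbf{K}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fe}{\mathfrak{e}}
\newcommand{\fg}{\mathfrak{g}}

\newtheorem{Def}{Definition}
\newtheorem{Ass}[Def]{Assumption}
\newtheorem{Thm}[Def]{Theorem}
\newtheorem{Lem}[Def]{Lemma}
\newtheorem{Prop}[Def]{Proposition}
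\theoremstyle{definition}
\newtheorem{Rmk}{Remark}
\newtheorem{Exm}[Rmk]{Example}

\title{Asymptotic completeness for $N$-body Schr\"odinger equations with long-range potentials on scattering manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider $N$ quantum particles on an asymptotically conic manifold. They interact through pair potentials which depend on the geodesic distance $d$ and decay like $d^{-\mu}$, $\mu>\sqrt3-1$. Coulomb singularities and long-range perturbations of the metric are allowed, and the metric at infinity is arbitrary. We prove that the modified channel wave operators exist and are complete. Every state splits asymptotically into a bound cluster that stays on the manifold and Euclidean bound states that escape along rays.
\end{abstract}

\section{Introduction}

This paper proves asymptotic completeness for the long-range quantum $N$-body problem on scattering manifolds. Itozaki \cite{It} constructed modified wave operators for one particle on such a manifold. We treat any number of interacting particles, and we obtain existence and completeness in the range of decay exponents of Derezi\'nski's Euclidean theorem \cite{De}.

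Let $(M,g)$ be a connected Riemannian manifold of dimension $n$. Suppose that $M=M_C\cup M_\infty$, where $M_C$ is compact and $M_\infty=(1,\infty)\times\del M\ni(r,\theta)$ for a closed manifold $\del M$. Extend $r$ smoothly to $M$, with $1/2\le r\le 1$ on $M_C$. Given masses $m_i>0$, we study
\begin{equation}\label{H}
H=\sum_{i=1}^N\Big(-\frac{1}{2m_i}\Delta_{x_i}+V_i(x_i)\Big)+\sum_{i<j}V_{ij}\big(d(x_i,x_j)\big)
\quad\text{on }\cH=L^2(M^N),
\end{equation}
where $d$ is the geodesic distance and the potentials are real.

\begin{Ass}\label{Ass}
The following hold for some $\mu>\sqrt3-1$.
\begin{enumerate}
\item[(i)] On $M_\infty$ we have $g=dr^2+r^2h(r)$, where $|\del_r^l\del_\theta^\alpha(h(r)-h)|\le C_{l,\alpha}r^{-\mu-l}$ for all $l,\alpha$ and a Riemannian metric $h$ on $\del M$.
\item[(ii)] $V_i$ is $C^1$ on $M_\infty$, with $|V_i|+r|\nabla V_i|\le Cr^{-\mu}$. On $M_C$ it is bounded apart from finitely many singularities of order $1/d$.
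\item[(iii)] $V_{ij}\in C^1(0,\infty)$ tends to $0$ at infinity, and $|V_{ij}'(s)|\le C(s^{-1-\mu}1_{s\ge1}+s^{-2}1_{s<1})$.
\end{enumerate}
If $n\le2$, we also require $V_i$ and $V_{ij}'$ to be bounded.
\end{Ass}

By Hardy's inequality, $H$ is self-adjoint on $H^2(M^N)$.

\begin{Exm}
For $n\ge3$ one may take $V_{ij}(s)=e_ie_j/s$ and let $V_i$ be the Coulomb potential of finitely many fixed nuclei, smoothed near their cut loci. The manifold may have several ends and trapped geodesics. No condition is imposed on the curvature of $h$.
\end{Exm}

We now describe the reference systems. Let $\cC=(0,\infty)\times\del M$ carry the cone metric $g_\infty=dr^2+r^2h$. For $v=(r,\theta)\in\cC$ put $tv=(tr,\theta)$. We identify $T_v\cC$ with $T_{tv}M$ by $t^{-1}$ times the differential of this dilation.

A cluster decomposition $a=(I_0;I_1,\dots,I_k)$ is a partition of $\{1,\dots,N\}$ into a distinguished, possibly empty set $I_0$ and $k\ge0$ nonempty sets, listed in a fixed order. Put $m_I=\sum_{i\in I}m_i$. Let $H^{I_0}$ be the operator \eqref{H} for the particles in $I_0$. For $v=(v_1,\dots,v_k)\in\cC^k$, let $H^l$ be the Euclidean Hamiltonian of the cluster $I_l$, with pair potentials $V_{ij}(|y_i-y_j|)$, on
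\[
X^l=\Big\{y\in(T_{v_l}\cC)^{I_l}:\ \sum m_iy_i=0\Big\}.
\]
We normalize the measure on $X^l$ so that $\prod_i dx_i=dz\,dy$ in Euclidean space, $z$ being the center of mass. Set
\[
H^a=H^{I_0}+\sum_{l=1}^kH^l,\qquad
\cH_a=\int^\oplus_{\cC^k}\cH_{\rm pp}(H^a)\,dv,\qquad
H_a=\sum_{l=1}^k\tfrac12m_{I_l}r(v_l)^2+H^a .
\]
Thus an escaping cluster is a section of a bundle of Euclidean bound states over the cone.

Fix $o\in M_C$. Let $W_a(t,v)$ be the sum of the potentials in \eqref{H} which do not occur in $H^a$, evaluated at $x_i=o$ for $i\in I_0$ and at $x_i=tv_l$ for $i\in I_l$. Put
\[
S_a(t,v)=\int_{t_0}^{\max(t,t_0)}W_a(s,v)\,ds,\qquad t_0=1+\sum_l r(v_l)^{-1}.
\]
Suppose that each $I_l$, $l\ge1$, lies in $M_\infty$ and has diameter less than a small fixed multiple of $r$. Then it has a Riemannian center of mass $z_l$ and internal coordinates $y_i=\exp_{z_l}^{-1}x_i$. For $\varphi\in\cH_a$ and such configurations define
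\[
(U_a(t)\varphi)(x)=t^{-nk/2}\exp\Big(i\sum_l\frac{m_{I_l}r(z_l)^2}{2t}-iS_a\big(t,\frac zt\big)\Big)\,
\big(e^{-itH^a}\varphi\big)\big(\frac zt,y,x_{I_0}\big),
\]
and put $U_a(t)\varphi=0$ elsewhere. These operators are uniformly bounded.

Our main result is the following.

\begin{Thm}\label{Main}
Under Assumption \ref{Ass}, the modified wave operators
\[
\Omega_a=\slim_{t\to+\infty}e^{itH}U_a(t):\cH_a\to\cH
\]
exist. They are isometries with mutually orthogonal ranges, $e^{isH}\Omega_a=\Omega_ae^{isH_a}$, and
\[
\cH=\bigoplus_a\operatorname{Ran}\Omega_a .
\]
In particular $H$ has no singular continuous spectrum, and the ranges with $k\ge1$ span $\cH_{\rm ac}(H)$.
\end{Thm}

The last sentence holds because $H_a$ is absolutely continuous for $k\ge1$, while $k=0$ gives the bound states of $H$. Complex conjugation gives the theorem for $t\to-\infty$.

\begin{Rmk}
We assume neither decay of the eigenfunctions of subsystems nor absence of eigenvalues at thresholds. For $M=\R^n$ the theorem is a position space form of the result of \cite{De} for radial pair potentials. We do not address $\mu\le\sqrt3-1$, although for $N=1$ the existence theorem of \cite{It} allows every positive decay rate.
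\end{Rmk}

Let us recall the earlier work. In Euclidean space, short-range $N$-body completeness is due to Sigal and Soffer \cite{SS}, and other proofs were found by Graf \cite{Gr} and Yafaev \cite{Ya93}. The exponent $\sqrt3-1$ was reached by Enss \cite{En} for three particles and by Derezi\'nski \cite{De} for all $N$. Accounts are given in \cite{DG,HS}.

Scattering manifolds were introduced by Melrose \cite{Me}. Their one-body time-dependent theory was developed by Ito and Nakamura \cite{IN} and Itozaki \cite{It}. Ito and Skibsted \cite{IS1,IS2} proved one-body completeness on more general ends, including long-range cases. Like them, we use a comparison dynamics of the type introduced by Yafaev \cite{Ya80}.

Vasy \cite{Va} proved propagation of singularities for geometric many-body Hamiltonians, and \cite{EMQV} contains a Mourre estimate in that setting. In those works the whole configuration space is a scattering manifold, which $M^N$ in general is not. Cano \cite{Ca} applied many-body methods to manifolds with a corner of codimension two. We know of no earlier completeness theorem for interacting particles on general scattering manifolds, even for short-range potentials.

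We comment on the proof. On a curved manifold the center of mass of a cluster does not separate. Derezi\'nski's argument confines a cluster at a threshold energy only to a region of size $t^\delta$, $\delta\approx\sqrt3-1$. Across this region the curvature changes the metric by $t^{2\delta-2}$, which is not integrable in time. Moreover, this error multiplies the momenta inside tightly bound subclusters, and these do not decay. The main work is to make the curvature act only on the momenta of well separated groups of particles, which we call slow momenta.

In Section \ref{S2} we measure slow momenta by a quadratic form $\cQ$ and construct functions whose Hessians are comparable to $\cQ$. We start from Graf's maximum construction \cite{Gr} and correct it on finitely many smaller scales. For an escaping cluster we insert a convex weight, as in Kendall's convex functions on small balls \cite{Ke}. We also introduce internal coordinates by developing polygons into $M$.

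In Section \ref{S3} we prove propagation estimates. The first is Graf's. The second adapts Derezi\'nski's idea of taking functions of a monotone first order observable. Our observable is a Wronskian, and it controls the size of the clusters and their slow momenta together. In Section \ref{S4} we compare the curved and the flat internal dynamics and prove Theorem \ref{Main}.

\medskip
\noindent\textbf{Notations.}
We give $M^N$ the metric $\sum m_ig$, identify vectors and covectors, and write $H=p^2/2+V$. Put $r_i=r(x_i)$, $d_{ij}=d(x_i,x_j)$, $\phi_*=\frac12\sum m_ir_i^2$, $|x|=(2\phi_*)^{1/2}$ and
\[
\pi=p-\nabla\phi_*/t,\qquad \cT=t\del_t+\nabla\phi_*\cdot\nabla,\qquad \bD=\del_t+i[H,\cdot],\qquad \psi_t=e^{-itH}\psi .
\]
We write $\lesssim$ for $\le$ up to a constant, and $\approx$ for two-sided bounds. The time $t$ is large. Local estimates are made where $|x|\lesssim t$. The norm of $H^1$ is $\|\cdot\|_1$, and $B=O(\kappa)$ for an operator means $|\langle w,Bw'\rangle|\lesssim\kappa\|w\|_1\|w'\|_1$.

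Let $\mu_0=\sqrt3-1$, so that $\mu_0^2=2-2\mu_0$. We may assume $\mu<0.734$. Fix
\[
\epsilon=\frac{\mu-\mu_0}{8},\quad \delta=\frac{\mu+\mu_0}{2},\quad\beta=2-2\delta,\quad
L=t^{\mu_0},\quad L'=t^\epsilon L,\quad \tau=t^{-\beta-\epsilon}.
\]
Then $0.533<\beta<0.536$, and
\begin{equation}\label{par}
L^{-\mu}+(L'/t)^2+(t^\epsilon/L)^{3/4}\lesssim\tau,\qquad t^{\delta-1-\mu}\le t^{-1-\epsilon}.
\end{equation}

\section{Classical mechanics}\label{S2}

This section contains the geometric constructions.

\subsection{Slow momenta}

Call a pair $ij$ \emph{near} if $d_{ij}\le\eta_1\min(r_i,r_j)$, where $\eta_1$ is a small constant. For a near pair, let $\bn_{ij}(\zeta)\in T_xM^N$ have the component $\zeta/m_i$ at $x_i$, the parallel transport of $-\zeta/m_j$ at $x_j$, and no other. Let $\bn_{i0}(\zeta)$ have the single component $\zeta/m_i$ at $x_i$. The near pairs and the symbols $i0$ are called \emph{edges}. When $\zeta$ is omitted, it is an arbitrary unit vector. Put $d_{i0}=t^{-\epsilon}r_i$ and
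\[
\lambda_{ij}=\min\Big(1,\frac{1+d_{ij}}{L}\Big)^{3/8},\qquad
\cQ(\xi)=\inf\Big\{\sum_e\lambda_e^2|\zeta_e|^2:\ \xi=\sum_e\bn_e(\zeta_e)\Big\}.
\]
A vector $\mathbf h$ is \emph{slow} if $|\mathbf h\cdot\bn_e|\lesssim\lambda_e$ for all edges. It then satisfies $|\mathbf h\cdot\xi|^2\lesssim\cQ(\xi)$. Similarly, for a symmetric tensor $T$,
\begin{equation}\label{crit}
|T(\bn_e,\cdot)|\lesssim\lambda_e^2\ \text{ for all }e\quad\Longrightarrow\quad|T(\xi,\xi')|^2\lesssim\cQ(\xi)\cQ(\xi').
\end{equation}
Choose finitely many vector fields $e_\nu$ that span $TM$ uniformly and satisfy $|\nabla^je_\nu|\lesssim r^{-j}$. Locally an orthonormal frame will do. For $I\subset\{1,\dots,N\}$ set
\[
p_I(\xi)=\Big(\sum_{i\in I}m_ig(e_\nu,\xi_i)\Big)_\nu,\qquad \lambda_I=\min\{\lambda_{ij}:i\in I,\ j\notin I\},
\]
where $j=0$ is allowed.

\begin{Lem}\label{gen}
$\cQ(\xi)\approx\sum_I\lambda_I^2|p_I(\xi)|^2$.
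\end{Lem}

\begin{proof}
The functionals $\lambda_Ip_I$ are slow, because $\lambda_I\le\lambda_{i0}$ for $i\in I$ and $\lambda_{i0}d_{ij}/r_i\lesssim\lambda_{ij}$ for near pairs. This gives one inequality.

For the other, take a spanning tree of $\{0,\dots,N\}$ which is minimal for the lengths $d_{ij}$. Its edges with $i,j\ne0$ satisfy $d_{ij}\lesssim d_{i0}$. Hence they are near, and $\lambda_{i0}d_{ij}/r_i\lesssim t^{-\epsilon}\lambda_{ij}$. Write $\xi=\sum\bn_e(\zeta_e)$ along the tree. If $I$ is the part that $e$ separates from $0$, minimality gives $\lambda_I=\lambda_e$. Therefore
\[
\lambda_e|\zeta_e|\lesssim\lambda_I|p_I(\xi)|+t^{-\epsilon}\sum_{e'}\lambda_{e'}|\zeta_{e'}| .
\]
Sum over $e$ and absorb the last term.
\end{proof}

We need symbol classes adapted to collisions. Place each particle in a chart of size $\approx r_i$ in which $\del^\alpha g=O(r^{-|\alpha|})$, using a common chart for near particles. For $\sigma\ge1$, let $S_\sigma(m)$ consist of the functions of $(t,x)$ whose derivatives of all orders are $O(m)$ with respect to the slowly varying metric
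\[
G_\sigma=\frac{dt^2}{t^2}+\sum_i\frac{|dx_i|^2}{r_i^2}+\sum_{ij\text{ near}}\frac{|dx_i-dx_j|^2}{(\sigma+d_{ij})^2}.
\]
This does not depend on the charts, since a change of chart multiplies $x_i-x_j$ by a smooth matrix. We have $S_{\sigma'}(m)\subset S_\sigma(m)$ for $\sigma\le\sigma'$. Each $\lambda_I$ is comparable to an element of $S_1(1)$.

\begin{Def}
A function $u$ is \emph{balanced} if $du(\bn_{ij})=0$ whenever $x_i=x_j$. It is \emph{tame of size $\sigma$} if it is balanced and
\[
u\in S_1(\sigma^2),\quad\nabla u\in S_1(\sigma),\quad\nabla^2u\in S_1(1),\quad
\nabla_iu\in S_1(r_i),\quad du(\bn_{ij})\in S_1(1+d_{ij}).
\]
\end{Def}

The last two conditions imply that the derivation $\nabla u\cdot\nabla$ preserves $S_1(1)$. Where all $r_i\ge\sigma$, a balanced element of $S_\sigma(\sigma^2)$ is tame of size $\sigma$. Indeed, the last condition is trivial for $d_{ij}\gtrsim\sigma$, and otherwise it follows by integrating from the diagonal. Tameness is preserved by $\cT$, and by $(u_1,u_2,\dots)\mapsto\sigma^2\Xi(u_1/\sigma^2,u_2/\sigma^2,\dots)$ for smooth $\Xi$.

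\subsection{Convex functions}

Let $B_l\subset\cC$ be the ball of small radius $\eta$ about a point $v_l^0$, and let $d_\infty$ be the distance of $\cC$. On $tB_l$ we use the $g$-orthonormal frame obtained by the Gram--Schmidt process from a fixed homogeneous $g_\infty$-orthonormal frame. For particles in $tB_l$, let $\bar\xi$ be the vector all of whose components in this frame equal the mass average of those of $\xi$.

We consider three functions of a group $I$ of particles, the last two for particles in $tB_l$:
\begin{align*}
\text{(A)}\quad&\phi=\tfrac12\sum m_ir_i^2,\qquad\qquad
\text{(B)}\quad\phi=\tfrac12\sum m_id_\infty(x_i,tv_l^0)^2,\\
\text{(C)}\quad&\phi=\frac1{2m_I}\sum_{i<j}m_im_j\,d_\infty(x_i,x_j)^2\Big(1+\Lambda\,\frac{d_\infty(x_i,tv_l^0)^2+d_\infty(x_j,tv_l^0)^2}{t^2}\Big).
\end{align*}
They are balanced, and $\cT\phi=2\phi$ where all $r_i>1$. Put $\fd=1$ in cases (A) and (B), and $\fd=(\diam I+L')/t$ in case (C). Then $|\nabla_i\phi|\lesssim\fd r_i$.

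In case (A), $\nabla^2\phi$ is $1+O(r_i^{-\mu})$ on the $i$-th factor. In case (C) we fix $\Lambda$ large and then $\eta$ small, and obtain
\begin{equation}\label{kendall}
\nabla^2\phi(\xi,\xi)\ge c|\xi-\bar\xi|^2+c(\diam I/t)^2|\xi|^2-Ct^{-\mu}|\xi|^2 .
\end{equation}
To see this, scale to $t=1$, replace $g$ by $g_\infty$, and consider one pair. Let $\Delta$ be the difference of its two velocities after parallel transport, and let $|\xi|$ refer to this pair. The Hessian of $d_\infty^2/2$ is $|\Delta|^2+O(d_\infty^2|\xi|^2)$. The Hessian of the weight is at least $c\Lambda|\xi|^2$. The mixed term is $O(\Lambda\eta\,d_\infty|\Delta||\xi|)$. Summing over pairs gives \eqref{kendall}.

Let $b$ be a partition whose clusters have diameters $\lesssim\sigma\ll r$. Let $\kappa_b$ move each particle to the Riemannian center of mass of its cluster, and put $\var_b=\sum m_id(x_i,(\kappa_bx)_i)^2$. In normal coordinates this center differs from the Euclidean one by terms of third order. Hence $\kappa_bx-x\in S_\sigma(\sigma)$ and, cluster by cluster,
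\begin{equation}\label{cm}
|\nabla d\kappa_b|\lesssim\sigma/r^2,\qquad |d\kappa_b\,\bn_{ij}|\lesssim\sigma d_{ij}/r^2\quad(i,j\text{ in one cluster}).
\end{equation}
The second bound follows from the first, since $d\kappa_b\bn_{ij}=0$ at $x_i=x_j$. Taylor's formula on the geodesic from $\kappa_bx$ to $x$ gives
\[
\phi-\phi\circ\kappa_b\in S_\sigma(\sigma^2),\qquad \phi-\phi\circ\kappa_b=\tfrac12(1+o(1))\var_b,
\]
where $o(1)$ is small for small $\eta$ and large $t,r$.

Let $c_0=\frac12\min m_i^2$. Let $\rmax$ be the maximum function, smoothed by convolution in each entry with a bump supported in $[-c_0/8,c_0/8]$. It is convex and commutes with adding a constant to all entries. Its first derivatives are nonnegative and sum to one. Entries more than $c_0/4$ below the largest can be omitted, and we call the others \emph{active}. Define
\begin{equation}\label{graf}
\phi^\sigma=\sigma^2\rmax_b\Big(\sigma^{-2}\phi\circ\kappa_b+\sum_{I\in b}m_I^2\Big).
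\end{equation}
Here $b$ ranges over the partitions with $\var_b\le C_1\sigma^2$. We take $C_1$ so large that the partition into singletons makes $b$ inactive near the boundary of this range. Let $q_b^\sigma$ be the derivative of $\rmax$ in the entry $b$. These functions form a partition of unity in $S_\sigma(1)$.

\begin{Lem}\label{sep}
The clusters of an active partition have diameters $\lesssim\sigma$ and mutual distances $\ge c\sigma$.
\end{Lem}

\begin{proof}
An active $b$ maximizes $-\var_b/(2\sigma^2)+\sum m_I^2$ to within $c_0$. Let $i\in I$ and $j\in I'\ne I$, let $z,z'$ be the centers of these clusters, and put $D=(d(\cdot,z)^2-d(\cdot,z')^2)/(2\sigma^2)$. The centers minimize the sums of squared distances. So moving $i$ to $I'$, or $j$ to $I$, shows that
\[
m_i\big(D(x_i)+2m_{I'}-2m_I+2m_i\big)\le c_0,\qquad
m_j\big(-D(x_j)+2m_I-2m_{I'}+2m_j\big)\le c_0 .
\]
Dividing by the masses and adding, we get $D(x_j)-D(x_i)\ge m_i+m_j$. The left side is $O((\sigma+d_{ij})d_{ij}/\sigma^2)$, so $d_{ij}\ge c\sigma$.
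\end{proof}

In flat space $\phi^\sigma$ depends only on the centers of tight clusters. On $M$ this fails by an error which is too large for our purposes. The next lemma corrects it.

\begin{Lem}\label{flatten}
Let $t^\epsilon\le s\le2L$, and consider the region where all $r_i\ge t^\epsilon s$. There is a function $\tilde\phi^s$ such that $\tilde\phi^s-\phi$ is tame of size $s$, $|\nabla^3\tilde\phi^s|\lesssim1/s$, and $\nabla^2\tilde\phi^s=T^s+\mathcal E^s$. Here $T^s\ge\sum_bq_b^s\kappa_b^*\nabla^2\phi$ and, with $\theta_{ij}=\min(1,(1+d_{ij})/s)$,
\[
|T^s|\lesssim1,\quad|T^s(\bn_{ij},\cdot)|\lesssim\theta_{ij},\quad
|\mathcal E^s|\lesssim t^{-\epsilon/2}\fd^2,\quad|\mathcal E^s(\bn_{ij},\cdot)|\lesssim t^{-\epsilon/2}\fd^2\theta_{ij}.
\]
\end{Lem}

\begin{proof}
Put $\fe=t^{-\epsilon}\fd^2$, and note that $s/r_i\lesssim t^{-\epsilon}\fd$. Suppose that $|\nabla^2\Phi|\lesssim1$ and $|\nabla_i\Phi|\lesssim\fd r_i$, and that the clusters of $b$ have diameters $\lesssim\sigma\le s$. By \eqref{cm}, for $i,j$ in one cluster,
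\begin{equation}\label{chain}
\begin{gathered}
|\nabla^2(\Phi\circ\kappa_b)-\kappa_b^*\nabla^2\Phi|\lesssim\fe\sigma/s,\qquad
|\kappa_b^*\nabla^2\Phi(\bn_{ij},\cdot)|\lesssim\fe d_{ij}/s,\\
|d(\Phi\circ\kappa_b)(\bn_{ij})|\lesssim\fe\sigma d_{ij}/s .
\end{gathered}
\end{equation}
Fix an integer $K\ge4/\epsilon$ and put $\sigma_\nu=s^{1-\nu/K}$. Then $t^{\epsilon/K}\le\sigma_{\nu-1}/\sigma_\nu\le t^{\epsilon/4}$. Define
\[
\Phi_0=\phi^s,\qquad\Phi_\nu=\sum_bq_b^{\sigma_\nu}\,\Phi_{\nu-1}\circ\kappa_b,\qquad\tilde\phi^s=\Phi_K .
\]
These functions are balanced, since by Lemma \ref{sep} only partitions which join $i$ and $j$ are active near $x_i=x_j$. We claim that
\begin{gather}
\Phi_\nu-\Phi_{\nu-1}\in S_{\sigma_\nu}(t^{\epsilon/4}\fe\,\sigma_\nu^2\sigma_{\nu-1}/s)\qquad(\nu\ge1),\label{ind1}\\
|\nabla^2\Phi_\nu(\bn_{ij},\cdot)|\lesssim\fe\sigma_\nu/s\qquad\text{for }d_{ij}<c\sigma_\nu .\label{ind2}
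\end{gather}
For $\nu=0$, \eqref{ind2} follows from \eqref{chain} and the chain rule in \eqref{graf}.

Assume the claims below $\nu$. The geodesic from $\kappa_bx$ to $x$ starts in a direction annihilated by $d\Phi_{\nu-1}$. Up to $O(\sigma_\nu^3/r^2)$, its velocity is a sum of vectors $\bn_{ij}(\zeta)$ with $|\zeta|,d_{ij}\lesssim\sigma_\nu$. Hence \eqref{ind2} for $\nu-1$ gives
\[
|\Phi_{\nu-1}\circ\kappa_b-\Phi_{\nu-1}|\lesssim\fe\,\sigma_\nu^2\sigma_{\nu-1}/s
\]
wherever $\var_b\lesssim\sigma_\nu^2$. This difference also lies in $S_{\sigma_\nu}(t^2)$. On $G_{\sigma_\nu}$-balls we interpolate between these two bounds, using derivatives of very high order. This loses an arbitrarily small power of $t$ and proves \eqref{ind1}.

In particular $\Phi_\nu$ has the two bounds required of $\Phi$. For \eqref{ind2}, fix an active $b_0$ and write
\[
\Phi_\nu=\Phi_{\nu-1}\circ\kappa_{b_0}+\sum_bq_b^{\sigma_\nu}(\Phi_{\nu-1}\circ\kappa_b-\Phi_{\nu-1}\circ\kappa_{b_0}).
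\]
The differences lie in $S_{\sigma_\nu}(\sigma_\nu^2)$, and $q_b^{\sigma_\nu}$ is a smooth function of the differences of the $\sigma_\nu^{-2}\phi\circ\kappa_{b'}$. In every term of $\nabla^2\Phi_\nu(\bn_{ij},\cdot)$, the direction $\bn_{ij}$ therefore falls on a function covered by \eqref{chain}. This proves \eqref{ind2}.

Tameness and the bound on third derivatives follow from \eqref{ind1}. Let $T^s$ be the sum of $\sum q_b^s\kappa_b^*\nabla^2\phi$ and the nonnegative term of $\nabla^2\phi^s$ which contains the second derivatives of $\rmax$. By \eqref{chain} and \eqref{ind1}, $|\mathcal E^s|\lesssim t^{\epsilon/4}\fe$, and $|T^s(\bn_{ij},\cdot)|\lesssim\fe d_{ij}/s$ for $d_{ij}<cs$. For such a pair take the largest $\nu$ with $d_{ij}<c\sigma_\nu$. Then \eqref{ind1} and \eqref{ind2} give
\[
|\nabla^2\Phi_K(\bn_{ij},\cdot)|\lesssim t^{\epsilon/4}\fe\sigma_\nu/s\lesssim t^{\epsilon/2}\fe\,\theta_{ij}.
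\]
The remaining bounds follow.
\end{proof}

In cases (B) and (C) put $R^s=\tilde\phi^s$. In case (A) we also have to detach the particles with small $r$. Let $\tilde\phi_O^s$ be the function of Lemma \ref{flatten} for a subgroup $O$ of outer particles. With $\sigma=t^\epsilon s$, put
\[
R^s=\sigma^2\rmax_O\big(\sigma^{-2}\tilde\phi_O^s+m_{O^c}+m_{O^c}^2\big).
\]
Move one particle into or out of an active $O$, as in Lemma \ref{sep}. For $i\in O$ and $j\notin O$ we find $r_i>\sigma$, $r_j\lesssim\sigma$ and $r_i-r_j\ge c\sigma$.

Hence $R^s$ is well defined, it is independent of $x_i$ when $r_i\le\sigma$, and $R^s-\phi$ is tame of size $\sigma$. Its Hessian is a convex combination of the $\nabla^2\tilde\phi^s_O$ plus a bounded nonnegative tensor. The latter is $O(\theta_{ij})$ on $\bn_{ij}$, and we include it in $T^s$. So the derivative bounds of Lemma \ref{flatten} hold for $R^s$.

Finally choose a smooth probability measure $\varpi_t(s)\,ds/s$ supported in $[t^\epsilon,2L]$. We require $\varpi_t\approx(s/L)^{3/4}$ on $[2t^\epsilon,L]$ and $|(t\del_t)^j\varpi_t|\lesssim(s/L)^{3/4}$. Define
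\[
R=\int R^s\,\varpi_t(s)\frac{ds}s .
\]
Put $\cQ_a=\cQ$ in case (A), and $\cQ_a(\xi)=\cQ(\xi-\bar\xi)+\fd^2|\bar\xi|^2$ in case (C). Then $\fd^2\cQ\lesssim\cQ_a\lesssim\cQ$.

\begin{Prop}\label{convex}
In all cases $R-\phi$ and $R_1=(\cT-2)R$ are tame of size $L'$, and
\begin{equation}\label{Rbound}
|\nabla^2R(\bn_e,\cdot)|\lesssim\lambda_e^2,\quad
|dR(\bn_{ij})|\lesssim d_{ij}\lambda_{ij}^2,\quad|\nabla_iR|\lesssim r_i\lambda_{i0}^2,\quad|\nabla^3R|\lesssim\tau .
\end{equation}
In cases (A) and (C), for a suitable $C$,
\begin{gather}
\nabla^2R(\xi,\xi)+C\tau|\xi|^2\approx\cQ_a(\xi)+\tau|\xi|^2,\label{hess}\\
|dR_1(\xi)|\lesssim L'\cQ_a(\xi)^{1/2},\qquad|dR(\xi)|+|d\phi(\xi)|\lesssim(\phi^{1/2}+L')\cQ_a(\xi)^{1/2}.\label{grad}
\end{gather}
In case (B), $\nabla R/t$ is slow.
\end{Prop}

\begin{proof}
Integrate the bounds for $R^s$, using $\int\theta_{ij}\varpi_t\,ds/s\lesssim\lambda_{ij}^2$. In case (A) only $s<t^{-\epsilon}r_i$ contributes to derivatives in $x_i$. This gives \eqref{Rbound}, except for its second inequality. That one follows from the first by integrating from the diagonal, since $R$ is balanced. By \eqref{crit}, the integral of $\mathcal E^s$ is bounded by $Ct^{-\epsilon/2}\fd^2\cQ\lesssim t^{-\epsilon/2}\cQ_a$.

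We prove the lower bound in \eqref{hess}, first in case (A). Fix a subgroup $I$ and let $D$ be the minimum of $L$ and all $d_{ij}$ with $i\in I$, $j\notin I$, including $j=0$. If $D\lesssim t^\epsilon$, then $\lambda_I^2\lesssim\tau$.

Otherwise let $s\in[cD,2cD]$ with $c$ small. This interval has measure $\approx\lambda_I^2$. For these $s$, every active $O$ contains $I$, and $I$ is a union of clusters of every active $b$. So $T^s(\xi,\xi)$ dominates an average of $c|p_I(d\kappa_b\xi)|^2$. The functional $p_I\circ d\kappa_b-p_I$ is $O(s/r)$, and it is $O(\min(d_{ij},s)/r)$ on $\bn_{ij}$. After multiplication by $\lambda_I$, it is thus $O(t^{-\epsilon}\fd)$ times a slow functional. We obtain
\[
\lambda_I^2|p_I(\xi)|^2\lesssim\int T^s(\xi,\xi)\varpi_t\frac{ds}s+t^{-2\epsilon}\fd^2\cQ(\xi)+C\tau|\xi|^2 .
\]
In case (C) we use \eqref{kendall} at $\kappa_bx$. The same argument gives this bound for $\lambda_I^2|p_I(\xi-\bar\xi)|^2$ and, taking $s\approx L$, for $\fd^2|\bar\xi|^2$. Now apply Lemma \ref{gen} and absorb the errors.

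The upper bound in case (A) is \eqref{crit}. In case (C), $R\in S_1(t^2\fd^2)$, and a field with constant frame components has $G_1$-length $O(1/t)$. Hence $\nabla^2R(\bar\xi,\bar\xi)\lesssim\fd^2|\bar\xi|^2$. We combine this with \eqref{crit} for $\xi-\bar\xi$ by the triangle inequality for the nonnegative form $\nabla^2R+C\tau$.

The gradient bounds follow by testing on the $\bn_e$ and, in case (C), on $\bar\xi$.
\end{proof}

\subsection{Coordinates along broken geodesics}

The frame identifies $X^l$ with a subspace of $(\R^n)^{I_l}$. The preceding constructions apply to $X^l$ with $\phi=|y|^2/2$ and without the edges $i0$. Here $\kappa_b$ is an orthogonal projection and no correction is needed. We denote the resulting form by $\cQ^l$. Write $y_{ij}=y_i-y_j$.

The gradient $Y^s=\sum q_b^s\kappa_by$ of \eqref{graf} satisfies $|Y^s-y|\lesssim s$, $|dY^s|\lesssim1$ and $|Y_i^s-Y_j^s|\lesssim|y_{ij}|$. If $|y_{ij}|<cs$, then $Y_i^s=Y_j^s$ and $dY^s\bn_{ij}=0$. Put
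\[
s_0=t^\delta,\qquad s_1=t^{2/3},\qquad s_2=t^{0.49}.
\]
For $v\in B_l$ and $|y|\lesssim s_0$, let $\gamma_i:[0,3]\to\R^n$ be the polygon with vertices $0,Y_i^{s_1},Y_i^{s_2},y_i$. Develop it into $M$ from $tv$. This means solving $x_i'=E_i\gamma_i'$, where $E_i$ is the parallel frame that starts at our frame. Let $\Psi_t(v,y)$ be the configuration of the end points. For bounded $y$ and large $t$ it is $(\exp_{tv}y_i)_i$.

We represent a tangent vector $(\dot v,\dot y)$ by $\xi_i=\bar\xi+\dot y_i\in\R^n$, where $\bar\xi$ gives the frame components of the velocity of $tv$. Put
\[
[\xi]^2=|\bar\xi|^2+t^{\beta-1}\cQ^l(\dot y)+t^{-1-\epsilon}|\xi|^2 .
\]

\begin{Lem}\label{dev}
$\Psi_t$ is a diffeomorphism onto its image, with the following properties.
\begin{enumerate}
\item[(i)] In the frames $E_i(3)$ we have $d\Psi_t=1+\bK$, $\bK=\bK_0+\bK_1$. Here $\bK_0\xi=\Omega y$, with a skew matrix $\Omega$ which is linear in $\bar\xi$ and $O(|\bar\xi|/t)$. Also $\bK_1=O(t^{-\beta})$, $\nabla_y\bK_1=O(t^{-1-\epsilon})$ and
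\[
|\xi'\cdot\bK\xi|\lesssim[\xi'][\xi].
\]
\item[(ii)] The field $\del_t+t^{-1}y\cdot\del_y$ is mapped to $\del_t+t^{-1}\sum r_i\del_{r_i}+\mathbf d$, where $\mathbf d=O(t^{-\beta})$ and $|\mathbf d\cdot\xi|\lesssim t^{-(1+\epsilon)/2}[\xi]$.
\item[(iii)] $V_{ij}(d_{ij})-V_{ij}(|y_{ij}|)$ is $O(t^{-1-\epsilon})$ as a form.
\end{enumerate}
The bounds on the sizes of $\bK_0,\bK_1,\nabla_y\bK_1,\mathbf d$ also hold for their $v$-derivatives.
\end{Lem}

\begin{proof}
Denote a variation by a dot. Let $Z_i=E_i^{-1}\dot x_i$, and let $\Omega_i$ be the covariant variation of $E_i$, expressed in that frame. Then $Z_i'=\dot\gamma_i'+\Omega_i\gamma_i'$ and $\Omega_i'=\mathrm{Rm}(\gamma_i',Z_i)$, where the curvature is $O(t^{-2})$. Integration by parts gives
\begin{equation}\label{jacobi}
Z_i(3)=\bar\xi+\dot y_i+\Omega y_i+\sum_{\nu=1}^3\mathbf k_i^\nu,\qquad
\mathbf k_i^\nu=\int_{\nu-1}^\nu\mathrm{Rm}(\gamma_i',Z_i)(y_i-\gamma_i)\,du .
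\end{equation}
Here $\Omega=\Omega_i(0)$ is the connection form of the frame. On the $\nu$-th segment, $|\gamma_i'|+|y_i-\gamma_i|\lesssim s_{\nu-1}$. By Gronwall's inequality, $|Z_i|\lesssim P_\nu:=|\bar\xi|+\max_j\sup_{u\le\nu}|\dot\gamma_j|$ there.

This gives the bounds on the size of $\bK_1$. A $y$-derivative costs at most $1/s_2$, and a $v$-derivative costs a constant. In the coordinates $(z_l/t,y)$ of the introduction, with the natural scaling, $d\Psi_t$ is close to the identity. So $\Psi_t$ is injective.

Since $y/s_0$ is slow and $t^{2\delta-2}\le t^{\beta-1}$, the term $\bK_0$ obeys the bound in (i). So does $\mathbf k^3=O(t^{-1.02}|\xi|)$.

Let $\nu=1,2$. If $|y_{ij}|<cs_\nu$, the first $\nu$ segments of $\gamma_i$ and $\gamma_j$ coincide, and so do their variations. The integrands of $\mathbf k_i^\nu$ and $\mathbf k_j^\nu$ then differ only through $y_{ij}$. Hence for all pairs
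\[
|\mathbf k_i^\nu-\mathbf k_j^\nu|\lesssim t^{-2}s_{\nu-1}^2\min(1,|y_{ij}|/s_\nu)P_\nu .
\]
Thus $\mathbf k^\nu$ is $t^{-2}s_{\nu-1}^2(L/s_\nu)^{3/8}P_\nu$ times a slow vector. The properties of $dY^s$ give $P_\nu\lesssim|\bar\xi|+(L/s_\nu)^{3/8}\cQ^l(\dot y)^{1/2}$. Now (i) follows from
\begin{equation}\label{expo}
t^{-2}s_{\nu-1}^2(L/s_\nu)^{3/4}\le t^{-0.48}\le t^{\beta-1}\qquad(\nu=1,2).
\end{equation}

For (ii), keep $v$ and $y/t$ fixed. The point $x/t$ is the end of the development of $\gamma/t$ for the rescaled metric. That metric and its frame have time derivatives $O(t^{-1-\mu})$, which contribute $O(t^{\delta-1-\mu})$ to $\mathbf d$. The rest is given by \eqref{jacobi} with $\bar\xi=\dot y=0$ and $\dot\gamma=t\,\frac{d}{dt}(\gamma/t)=O(s_1/t)$. By \eqref{expo}, its pairing with $\xi$ is $O(t^{(\beta-1)/2-1/3}+t^{-(1+\epsilon)/2})[\xi]$. This suffices.

For (iii), let $\nu\le2$ index the last common vertex of $\gamma_i$ and $\gamma_j$ guaranteed by $|y_{ij}|<cs_\nu$, with $\nu=0$ if there is none. The remaining polygons have lengths $\lesssim s_\nu$, and their vertices differ by $O(|y_{ij}|)$. Apply \eqref{jacobi} to the linear interpolation between them, in normal coordinates at that vertex. We get $d_{ij}=|y_{ij}|(1+O(s_\nu^2/t^2))$. The difference of the potentials is therefore bounded by a multiple of
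\[
t^{-2}s_0^2s_1^{-\mu}+t^{-2}s_1^2s_2^{-\mu}+t^{-2}s_2^2(1+|y_{ij}|^{-1})\lesssim t^{-1.02}(1+|y_{ij}|^{-1}).
\]
Hardy's inequality finishes the proof. The singular term is absent if $n\le2$.
\end{proof}

\section{Propagation estimates}\label{S3}

In this section $\psi$ lies in a fixed bounded spectral subspace of $H$. All bounds are proportional to the appropriate power of $\|\psi\|$. We write $\cQ[u]=\int\cQ(\pi u)$, and similarly for the other forms.

\subsection{Localization of the velocities}

Let $R$ be a function from Proposition \ref{convex}, or a sum of such functions for groups at mutual distances $\gtrsim t$. Start from the identity
\[
i[H,\Re\nabla R\cdot p]=p\nabla^2Rp-\tfrac14\Delta^2R-\nabla R\cdot\nabla V
\]
and substitute $p=\pi+\nabla\phi_*/t$. This gives
\begin{align*}
t\,\bD^2(R/t)={}&\pi\nabla^2R\,\pi+\frac2t\Re\big(\nabla R_1+(1-\nabla^2\phi_*)\nabla R\big)\cdot\pi\\
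&+t^{-2}(\cT-1)R_1-\nabla R\cdot\nabla V-\tfrac14\Delta^2R .
\end{align*}
We have $(1-\nabla^2\phi_*)\nabla R=O(t^{1-\mu})$ and $(\cT-1)R_1=O(L'^2)$. One integration by parts gives $\Delta^2R=O(\tau)$.

By \eqref{Rbound}, $\nabla R\cdot\nabla V=O(L^{-\mu})$, because $d^{-\mu}\min(1,d/L)^{3/4}\le L^{-\mu}$. For pairs which are not near we use $r_i+r_j\lesssim d_{ij}$, and only the Lipschitz continuity of the distance. Altogether
\begin{equation}\label{D2}
t\,\bD^2(R/t)=\pi\nabla^2R\,\pi+\frac2t\Re\nabla R_1\cdot\pi+O(\tau).
\end{equation}
The same computation applies to $\tilde R=t^2\Theta(R/t^2)$, for smooth $\Theta$, and gives
\begin{equation}\label{D2b}
t\,\bD^2(\tilde R/t)=\pi\big(\Theta'\nabla^2R+t^{-2}\Theta''dR\otimes dR\big)\pi+O(t^{-\epsilon}).
\end{equation}
The tensor in \eqref{D2b} is bounded by $C\cQ$.

\begin{Lem}\label{Graf}
For every $K$, $\displaystyle\int^\infty\!\!\int_{|x|\le Kt}\cQ(\pi\psi_t)\,dx\,\frac{dt}t\lesssim\|\psi\|^2$.
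\end{Lem}

\begin{proof}
Let $\chi\in C_0^\infty((K_0,\infty))$ be real, and evaluate it at $|x|/t$. Commuting $\chi$ with an energy cutoff gives $\|\chi\psi_t\|_1\le C\|\chi\psi_t\|+O(1/t)\|\psi\|$, where $C$ depends only on the energy bound. The bounded observable $\int_{|x|/t}^\infty\chi^2$ has Heisenberg derivative $t^{-1}\chi(|x|/t-\Re\nabla|x|\cdot p)\chi$. For large $K_0$ it follows that $\int\|\chi\psi_t\|_1^2dt/t\lesssim\|\psi\|^2$.

Now take $K\ge K_0$, and take $R$ of type (A) for all $N$ particles. Let $\Theta(z)=z$ for $z\le K^2$, and let $\Theta$ be constant for $z\ge2K^2$. The observable $\bD(\tilde R/t)$ is $O(1)$. Integrate \eqref{D2b} and use \eqref{hess}. The transition region of $\Theta$ is controlled by the first step.
\end{proof}

The following notion records the errors which we can afford.

\begin{Def}
Let $\cN=\cN_t$ be a family of seminorms. A family $u=u(t)$, bounded in $H^1$, is an \emph{$\cN$-packet} for a Hamiltonian $\tilde H(t)$ if $\cN(u)\in L^2(dt)$ and
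\[
|\langle w,(\del_t+i\tilde H)u\rangle|\le\fg(t)\,\cN(w)
\]
for some $\fg\in L^2(dt)$ and all test functions $w$.
\end{Def}

For two such packets,
\begin{equation}\label{pair}
\Big|\frac d{dt}\langle u,u'\rangle\Big|\le\fg\,\cN(u')+\fg'\cN(u).
\end{equation}
In particular $\|u(t)\|$ converges. Also $t^{1/2}\cN(u)\to0$ along some sequence of times.

Fix a decomposition $a$ and distinct points $v_1^0,\dots,v_k^0\in\cC$. For small $\eta$, let $\mathcal U_t$ be the set where $r_i<\eta t$ for $i\in I_0$ and $x_i\in tB_l$ for $i\in I_l$. Packets and test functions on $M^N$ will be supported in $\mathcal U_t$, at distance $\gtrsim t$ from its boundary.

Let $R'$ be the sum of the function of type (A) for $I_0$ and those of type (B) for $I_1,\dots,I_k$. Put $\chi_t=\Theta(R'/t^2)$, where $\Theta=1$ near $(-\infty,0]$ and $\Theta$ vanishes beyond a small multiple of $\eta^2$. As a function of $x/t$, $\chi_t$ converges uniformly to a function $\chi$ which equals one near the chosen configuration. Define
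\[
J=\bD(t\chi_t)=\chi_t+\cT\chi_t+\Re\,t\nabla\chi_t\cdot\pi,\qquad
\cN_1(w)^2=t^{-1}\cQ[w]+t^{-1-\epsilon}\|w\|_1^2 .
\]

\begin{Lem}\label{u1}
$u_1=J\psi_t$ is an $\cN_1$-packet for $H$, and
\begin{equation}\label{u1b}
\|u_1-\chi_t\psi_t\|_1^2\lesssim\int_{\mathcal U_t}\cQ\big(\pi(H+i)\psi_t\big)+t^{-\epsilon}\|\psi\|^2 .
\end{equation}
\end{Lem}

\begin{proof}
The function $\cT\chi_t$ and its gradient are $O(\tau)$. The field $t\nabla\chi_t$ is slow, and $[H,\Re\,t\nabla\chi_t\cdot\pi]=O(1/t)$. Since $\|w\|_1\lesssim\|(H+i)w\|_{H^{-1}}$, this gives \eqref{u1b}. Lemma \ref{Graf} then gives $\cN_1(u_1)\in L^2$. Finally $(\del_t+iH)u_1=\bD^2(t\chi_t)\psi_t$, which is estimated by \eqref{D2b} and Lemma \ref{Graf}.
\end{proof}

\subsection{Localization of the clusters}

From now on, $\phi$, $R$ and $\cQ_a$ denote the sums of the objects of type (A) for $I_0$ and of type (C) for $I_1,\dots,I_k$. Let $0<\omega(t)\le t^\beta$ be concave and nondecreasing, with $t\dot\omega+t^2|\ddot\omega|\lesssim\omega$. Consider the Wronskian
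\[
A_\omega=\omega\,\bD(R/t)-\dot\omega R/t,\qquad \bD(R/t)=t^{-2}(R+R_1)+t^{-1}\Re\nabla R\cdot\pi .
\]
Put $A=A_\omega$ for $\omega=t^\beta$, and set
\[
\cN_2(w)^2=\cN_1(w)^2+t^{\beta-1}\big(\cQ_a[w]+t^{-2}\langle w,\phi w\rangle\big).
\]
By \eqref{D2}, $\bD A_\omega=\mathbf c+O(t^{-1-\epsilon})$, where
\[
\mathbf c=\frac\omega t\Big(\pi\nabla^2R\,\pi+\frac2t\Re\nabla R_1\cdot\pi\Big)-\frac{\ddot\omega}t\phi .
\]
By \eqref{hess}, \eqref{grad} and \eqref{par},
\begin{equation}\label{c}
\begin{gathered}
\langle w,\mathbf cw\rangle\ge c\frac\omega t\cQ_a[w]+\frac{|\ddot\omega|}t\langle w,\phi w\rangle-Ct^{-1-\epsilon}\|w\|_1^2,\\
|\langle w,\mathbf cw'\rangle|\lesssim\cN_2(w)\cN_2(w').
\end{gathered}
\end{equation}

Let $\mathcal F$ be the set of real Schwartz functions with compactly supported Fourier transform. For bounded $\sigma$, the operator $e^{i\sigma A_\omega}$ is a flow combined with a phase. It is uniformly bounded on $H^1$ and moves $x/t$ by $O(t^{\beta-1})$. We may therefore cut off $R$ near $\del\mathcal U_t$, which makes $A_\omega$ self-adjoint and does not affect what follows.

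\begin{Lem}\label{calc}
Let $F'=f_1f_2$ with $f_1,f_2\in\mathcal F$. Then
\[
\bD F(A_\omega)=\tfrac12\big(f_1(A_\omega)\,\mathbf c\,f_2(A_\omega)+f_2(A_\omega)\,\mathbf c\,f_1(A_\omega)\big)+O(t^{-1-\epsilon}).
\]
If $F'\in\mathcal F$, then $F(A_\omega)$ is bounded for $\|\cdot\|_1$, $\cN_1$ and $\cN_2$. The bounds are uniform in $\omega$ and under translations of $F$.
\end{Lem}

\begin{proof}
Consider polynomials in $\pi$ of a fixed degree with coefficients in $S_1(1)$. The derivation $\nabla R\cdot\nabla$ preserves $S_1(1)$, and $\nabla^2R\in S_1(1)$. So commutation with $A_\omega$ maps this class into $t^{\beta-1}$ times itself. The operator $\mathbf c$ lies in $t^{\beta-1}$ times this class, with degree two. Since $3(\beta-1)<-1-\epsilon$,
\begin{equation}\label{taylor}
e^{i\sigma A_\omega}\mathbf c\,e^{-i\sigma A_\omega}=\mathbf c+i\sigma[A_\omega,\mathbf c]+O(t^{-1-\epsilon}).
\end{equation}
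Write both sides of the assertion as Fourier integrals, using
\[
\bD e^{i\sigma A_\omega}=i\sigma\int_0^1e^{iu\sigma A_\omega}(\bD A_\omega)e^{i(1-u)\sigma A_\omega}du .
\]
In each integrand pull out equal exponentials on the left and right, and apply \eqref{taylor}. The linear terms cancel by symmetry. The leading terms agree because $F'=f_1f_2$.

By Lemma \ref{gen}, $\cN_1$ and $\cN_2$ are equivalent to $t^{-(1+\epsilon)/2}\|w\|_1+\sum\|Bw\|$. Here the finitely many operators $B$ have degree at most one and lie in $t^{(\beta-1)/2}$ times the above class. The same Fourier integrals give $\|[B,F(A_\omega)]w\|\lesssim t^{3(\beta-1)/2}\|w\|_1$, and similarly $\|[\pi,F(A_\omega)]w\|\lesssim\|w\|_1$. This proves the second assertion.
\end{proof}

Take $F'=f^2$ with $f\in\mathcal F$. Lemmas \ref{u1} and \ref{calc} and \eqref{c} give
\begin{equation}\label{mono}
\frac d{dt}\langle u_1,F(A_\omega)u_1\rangle\ge c\frac\omega t\cQ_a[f(A_\omega)u_1]+\frac{|\ddot\omega|}t\big\|\phi^{1/2}f(A_\omega)u_1\big\|^2-h(t).
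\end{equation}
The function $h\in L^1$ is independent of $\omega$ and of translations of $F$.

Let $G=G_0(t^{-2\delta}\phi)$, where $G_0=1$ on $[0,1]$ and $G_0=0$ on $[2,\infty)$. We include in $G$ a cutoff in $x/t$, supported in $\mathcal U_t$, which equals one near $\operatorname{supp}\chi$. On the support of $G$, the escaping clusters have diameters $\lesssim t^\delta$, and $r_i\lesssim t^\delta$ for $i\in I_0$. If $w$ is supported where $\phi\lesssim t^{2\delta}$ and the cutoff equals one, then \eqref{grad} gives
\begin{equation}\label{ident}
\|Aw\|+\|(1-G)w\|+\|(J-\chi_t)w\|\lesssim t^{1/2}\cN_2(w).
\end{equation}
The bound for $1-G$ does not need the restriction on $\phi$.

\begin{Prop}\label{u2}
For $f\in\mathcal F$, the family $u_2=Gf(A)^2J\psi_t$ is an $\cN_2$-packet for $H$. If $\psi\ne0$, then one can choose $a$, $v^0$ and $f$, with $f(0)=1$, so that $\lim\|u_2\|>0$.
\end{Prop}

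\begin{proof}
Integrating \eqref{mono} with $\omega=t^\beta$ gives $\cN_2(f(A)u_1)\in L^2$ for every $f\in\mathcal F$, and so also for $f'$. Apply Lemma \ref{calc} with $F=f^2$, and use \eqref{c}. It follows that $f(A)^2u_1$ is an $\cN_2$-packet.

Multiplication by $G$ is bounded for $\cN_2$. The derivative $\bD G$ is supported where $\phi\approx t^{2\delta}$, and it equals $O(1/t)+t^{-2\delta}\Re G_0'\nabla\phi\cdot\pi$. By \eqref{grad}, $|\langle w,(\bD G)w'\rangle|\lesssim\cN_2(w)\cN_2(w')$. This proves the first assertion.

Let $\psi\neq0$. By Lemma \ref{Graf} there are times $t_j\to\infty$ at which the integrals of $\cQ(\pi\psi_t)$ and $\cQ(\pi(H+i)\psi_t)$ over every region $|x|\le Kt$ tend to zero. The distributions of $x/t$ in $\psi_t$ are tight, because $\||x|\psi_t\|\lesssim t$ on a dense set of vectors. Along a subsequence they converge to a nonzero measure $\nu$ on the $N$-th power of the cone with its apex.

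This space is the union of the sets $Z_a$ on which exactly the particles in $I_0$ are at the apex and exactly those in a common $I_l$ coincide elsewhere. Choose $a$ with $\nu(Z_a)>0$, and choose $v^0$ in the support of $\nu|_{Z_a}$. Then $m=\int_{Z_a}\chi^2d\nu>0$. By \eqref{u1b}, $u_1-\chi_t\psi_t\to0$ and $\cQ[u_1]\to0$ at the times $t_j$.

Let $F$ increase from $0$ to $1$, with $F(0)=1/2$ and $F'$ the square of an element of $\mathcal F$. Write $\langle\cdot\rangle_t$ for the expectation in $u_1(t)$. Given $T$, take $\omega=t^\beta$ for $t\le T$, and take $\omega$ constant for $t\ge2T$. At the times $t_j$, Duhamel's formula and \eqref{grad} give $(F(A_\omega)-F(\omega\phi/t^2))u_1\to0$. The limit of $\phi/t^2$ vanishes on $Z_a$, so $\lim_j\langle1-F(A_\omega)\rangle_{t_j}\ge m/2$. Using \eqref{mono} from $T$ to $t_j$, and the convergence of $\|u_1\|$, we conclude that
\[
\liminf_{T\to\infty}\langle1-F(A)\rangle_T\ge m/2 .
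\]
Next, \eqref{mono} gives $\langle1-F(A+K)\rangle_t\le\langle1-F(A+K)\rangle_T+o(1)$ for $t\ge T\to\infty$, uniformly in $K$. For fixed $T$, the first term on the right tends to zero as $K\to\infty$. Hence, for some $K$,
\[
\liminf_{t\to\infty}\langle F(A+K)-F(A)\rangle_t\ge m/4 .
\]
The function $F(\cdot+K)-F$ tends to zero at infinity. Take $f=f_0(\cdot/K')$ with $f_0\in\mathcal F$, $f_0(0)=1$ and $K'$ large. Then $\lim\|f(A)^2u_1\|^2\ge m/8$. By \eqref{ident}, $(1-G)f(A)^2u_1\to0$ along a sequence. Since $\|u_2\|$ converges, its limit is positive.
\end{proof}

\subsection{States with zero velocity}

\begin{Lem}\label{zero}
If $\|1_{|x|\ge\varepsilon t}\psi_t\|\to0$ for every $\varepsilon>0$, then $\psi\in\cH_{\rm pp}(H)$. The same holds for the Euclidean operators $H^l$.
\end{Lem}

\begin{proof}
Let $A_0=\Re\sum\tilde\chi(r_i)r_iD_{r_i}$, where $\tilde\chi=0$ near $M_C$ and $\tilde\chi=1$ at infinity. The flow of $A_0$ preserves $H^2$, and $\mathcal B=i[H,A_0]$ is a bounded form on $H^1$. So $H\in C^1(A_0)$.

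Let $\varrho_H(E)$ be the infimum of $\liminf\langle\psi_j,\mathcal B\psi_j\rangle$ over all normalized sequences with $(H-E)\psi_j\to0$. This is the best constant in the strict Mourre estimate, and it is lower semicontinuous. We use two known results.
\begin{itemize}
\item For a Euclidean $N$-body operator and the generator of dilations, $\varrho\ge0$, and $\varrho>0$ outside the countable set of thresholds and eigenvalues \cite{FH}, \cite[Chapter 9]{ABG}.
\item For a tensor sum of two operators which are bounded below and of class $C^1$, we have $\varrho(E)=\inf_{E_1+E_2=E}(\varrho_1(E_1)+\varrho_2(E_2))$ \cite[Theorem 8.3.6]{ABG}.
\end{itemize}
We show by induction on $N$ that $\varrho_H\ge0$ and that its zero set is countable. A weak limit of a sequence as above is zero or an eigenvector. By the virial theorem, subtracting it does not change the limit of $\langle\psi_j,\mathcal B\psi_j\rangle$. It therefore suffices to bound this limit for weakly null sequences.

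Take a quadratic partition of unity $\{j_\alpha\}$ on $M^N$ with supports of diameter $\lesssim K$, bounded overlap, and first two derivatives $O(1/K)$. The IMS formula gives
\[
\sum_\alpha\Big(\langle j_\alpha\psi_j,\mathcal Bj_\alpha\psi_j\rangle+K\|(H-E)j_\alpha\psi_j\|^2\Big)\le\langle\psi_j,\mathcal B\psi_j\rangle+O(1/K)+o(1).
\]
Each fixed term tends to zero as $j\to\infty$. So there are unit vectors supported in boxes of size $K$ which tend to infinity and satisfy the same bound.

Along a subsequence, a proper subset $I_0$ of the particles stays bounded, and the others form groups with bounded mutual distances. In normal coordinates on these boxes, $H$ converges as a map $H^2\to L^2$, and $\mathcal B$ converges as a form on $H^1$. The limits are $H^{I_0}+H_{\rm Eucl}$ and its commutator, where $H_{\rm Eucl}$ is the Euclidean Hamiltonian of the groups. Let $K\to\infty$. The limit of $\langle\psi_j,\mathcal B\psi_j\rangle$ is then at least $\varrho_{H^{I_0}+H_{\rm Eucl}}(E)$ for one of finitely many such operators. By the two cited results and the induction hypothesis, these functions are nonnegative with countable zero sets. This completes the induction.

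The hypothesis of the lemma holds for eigenvectors and is preserved by smooth energy cutoffs. If the lemma failed, it would thus hold for some $\psi\ne0$ of bounded energy with $\langle\psi_t,\mathcal B\psi_t\rangle\ge c>0$ for all $t$. Let $\chi'$ be a smooth cutoff to $|x|\le2\varepsilon T$, equal to one for $|x|\le\varepsilon T$. On $[T,2T]$ we have $\langle\chi'\psi_t,A_0\chi'\psi_t\rangle=O(\varepsilon T)$. Its derivative is at least $c-o(1)$, because the $H^1$ norm of $\psi_t$ on $|x|\ge\varepsilon T$ tends to zero by interpolation. This is impossible for small $\varepsilon$. The last argument also applies to $H^l$.
\end{proof}

\section{Proof of Theorem \ref{Main}}\label{S4}

\noindent\textbf{Outline of the proof.}
We convert solutions of the full equation, and solutions of a flat model equation, into packets for the same Hamiltonian. By \eqref{pair}, their inner products converge. Used in one direction, this gives the wave operators. Used in the other, it gives completeness. We first state the key estimate and deduce the theorem from it.

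\medskip
Fix $a$ and $v^0$. Choose coordinates on $B_1\times\dots\times B_k$ in which the volume of the cone is Lebesgue measure. The model space is
\[
\mathcal K=L^2(\R_v^{nk})\otimes L^2(M^{I_0}\times X^1\times\dots\times X^k).
\]
We write $x^a=(x_{I_0},y)$ for the internal variables and put $\pi_v=D_v/t$. On $\mathcal K$, the symbols $H^1$ and $\|\cdot\|_1$ refer to the internal variables only.

Let $W,S$ be $W_a,S_a$, cut off in $v$ outside a neighborhood of the supports in use. Their Lipschitz constants in $v$ are $O(t^{-\mu})$ and $O(t^{1-\mu})$. The model Hamiltonian is $H^a+W$, and its evolution is $U_0(t)=e^{-iS}e^{-itH^a}$.

Lemmas \ref{Graf}--\ref{calc}, the first assertion of Proposition \ref{u2}, and \eqref{ident} apply to $H^a$ with the same proofs. One uses type (A) for $I_0$ and the flat functions on the $X^l$, both for $R$ and for $R'$. Then
\[
\phi^a=\tfrac12\sum_{i\in I_0}m_ir_i^2+\tfrac12|y|^2,\qquad \pi^a=p^a-\nabla\phi^a/t,
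\]
and both $\cQ$ and $\cQ_a$ become $\cQ^a=\cQ_{I_0}+\sum\cQ^l$. We mark the resulting operators by a superscript $a$. Note that $J^a=1$ where $|x^a|\le ct$. The seminorm $\cN_2$ becomes $\cM$, where we define
\begin{gather*}
\cM(w)^2=t^{\beta-1}\big(\cQ^a[w]+t^{-2}\langle w,\phi^aw\rangle\big)+t^{-1-\epsilon}\|w\|_1^2,\\
\cN_2'(w)^2=\cM(w)^2+t^{-1}\|\pi_vw\|^2,\qquad\cN_3(w)^2=\cM(w)^2+\|\pi_vw\|^2 .
\end{gather*}
From now on, packets in $\mathcal K$ are supported where $|x^a|\lesssim t^\delta$. Smooth cutoffs at this scale are bounded for all three seminorms, so we may restrict test functions in the same way.

Apply $\Psi_t$ to each escaping cluster, leaving $x_{I_0}$ unchanged. Let $\mathsf j$ be the Jacobian. Define the local isometry
\[
\cI u=e^{i|y|^2/2t}\,\mathsf j^{1/2}\Big(e^{-i\sum_{i\notin I_0}m_ir_i^2/2t}\,u\Big)\circ\Psi_t .
\]
For $0<\rho\le1$ put $\Gamma_\rho=\exp(-\rho|D_v|^2/t)$. For $f\in\mathcal F$ with $f(0)=1$ put
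\[
\cJ=\Gamma_\rho\,\cI\,Gf(A)^2J,\qquad\cJ_0=\Gamma_1G^af(A^a)^2J^a .
\]
If $k=0$, then $\cI$ and $\Gamma_\rho$ are absent.

\begin{Prop}\label{key}
Let $\psi\in\cH$ and $\varphi\in\mathcal K$ lie in fixed bounded spectral subspaces of $H$ and $H^a$. Then $\cJ\psi_t$ and $\cJ_0U_0\varphi$ are $\cN_3$-packets for $H^a+W$, with bounds proportional to $\|\psi\|$ and $\|\varphi\|$. If $\psi\ne0$, one can choose $a,v^0,f,\rho$ so that $\lim\|\cJ\psi_t\|>0$.
\end{Prop}

\begin{proof}[\bf Proof of Theorem \ref{Main}]
Integrate \eqref{pair} for these two packets. Take the supremum over unit vectors $\psi$, or over unit vectors $\varphi$. For every $h\in C_0^\infty(\R)$, we find that the limits
\begin{equation}\label{limits}
\lim_{t\to\infty}h(H)e^{itH}\cJ^*\cJ_0U_0\varphi,\qquad\lim_{t\to\infty}h(H^a)U_0^*\cJ_0^*\cJ\psi_t
\end{equation}
exist in norm.

\emph{Existence.} Let $\varphi=\alpha\otimes\varphi^a$, where $\alpha\in C_0^\infty(\R^{nk})$ and $H^a\varphi^a=E\varphi^a$. Regard $\chi$ as a function of $v$, by restriction to $Z_a$. We claim that
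\begin{equation}\label{approx}
\cJ^*\cJ_0U_0\varphi-U_a(t)(\chi\varphi)\to0\quad\text{in }H^{-1}.
\end{equation}
The operators $\cJ_0:H^1\to L^2$ and $\cJ^*:L^2\to H^{-1}$ are uniformly bounded. So in $w=U_0\varphi=e^{-itE-iS}\alpha\otimes\varphi^a$ we may replace $\varphi^a$ by a smooth function of compact support. Then
\[
t\,\cN_3(w)^2\lesssim t^\beta L^{-3/4}+t^{-\epsilon}+t^{1-2\mu}\to0 .
\]
We have $\|(1-\Gamma_\rho)w\|\le t^{1/2}\|\pi_vw\|$ and $\|(f(A)^2-1)w'\|\lesssim\|Aw'\|$. Use these bounds, \eqref{ident}, and the equivalence of seminorms in Lemma \ref{transfer} below. Asymptotically, $J$ acts as $\chi$, and the other cutoffs act as the identity near $\operatorname{supp}\chi$. For bounded $y$ the map $\Psi_t$ gives the center of mass coordinates, and
\[
\sum_{i\in I_l}m_ir_i^2=m_{I_l}r(z_l)^2+O(1).
\]
This proves \eqref{approx}.

The same approximation shows that $U_a(t)(\chi\varphi)$ is arbitrarily close in $L^2$ to a family bounded in $H^1$. So the factor $h(H)$ can be removed from \eqref{limits}, and $\Omega_a(\chi\varphi)$ exists. As $v^0$, $\alpha$ and $\varphi^a$ vary, these vectors span a dense subspace of $\cH_a$. Thus $\Omega_a$ exists.

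On this subspace $\|U_a(t)\varphi\|\to\|\varphi\|$, and the states of different $a$ have asymptotically disjoint supports. Expanding the phases gives $U_a(t+s)\varphi-U_a(t)e^{-isH_a}\varphi\to0$. This proves isometry, orthogonality and intertwining.

\emph{Completeness.} The orthogonal complement of the ranges reduces $H$. Suppose that it contains a vector $\psi\neq0$, which we may take of bounded energy. Choose the parameters so that $u=\cJ\psi_t$ has $\lim\|u\|>0$.

Let $\Xi$ be the second limit in \eqref{limits}. The vector $\cJ_0^*u$ is supported where $|x^a|=o(t)$. The operator $h(H^a)$ commutes with smooth functions of $x^a/t$ up to $O(1/t)$. Hence $\|1_{|x^a|\ge\varepsilon t}e^{-itH^a}\Xi\|\to0$ for every $\varepsilon>0$. Lemma \ref{zero}, applied in each tensor factor, gives
\[
\Xi\in L^2(\R^{nk})\otimes\cH_{\rm pp}(H^a).
\]
On the other hand, for $\varphi=\alpha\otimes\varphi^a$ as above and real $h$, \eqref{approx} gives
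\[
\langle\varphi,\Xi\rangle=h(E)\langle\Omega_a(\chi\varphi),\psi\rangle=0 .
\]
So $\Xi=0$, that is, $h(H^a)\cJ_0^*u\to0$ for every $h$.

Along some sequence $t^{1/2}\cN_3(u)\to0$. There $\cJ_0^*u-u\to0$, by \eqref{ident} for $H^a$ and the bound on $1-\Gamma_1$. Since $u$ is bounded in $H^1$, it follows that $u\to0$ along this sequence. This contradicts $\lim\|u\|>0$.
\end{proof}

It remains to prove Proposition \ref{key}. We need two lemmas.

\begin{Lem}\label{transfer}
Where $\phi\lesssim t^{2\delta}$, we have $\cN_2(w)\approx\cN_2'(\cI w)$. The family $\cI u_2$ is an $\cN_2'$-packet for $H^a+W+\mathbf E$, where $\mathbf E$ is symmetric and
\begin{equation}\label{E}
|\langle w,\mathbf Ew'\rangle|\lesssim\cN_3(w)\cN_3(w'),\qquad\mathbf E=\pi_v\mathbf a\,\pi_v+\Re\,\pi_v\mathbf b+\mathbf b' .
\end{equation}
Here $\mathbf a$ is a bounded matrix function, and $\mathbf b,\mathbf b'$ are operators of orders one and two in $y$. Their coefficients are $O(t^{-\beta/2})$ and $O(t^{-\beta})$, respectively. These bounds persist under $v$-derivatives.
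\end{Lem}

\begin{proof}
It suffices to discuss one escaping cluster. Removing the phase $\sum m_ir_i^2/2t$ turns its kinetic energy into $\pi^2/2$. It also turns $\del_t$ into the Lie derivative of half-densities along $\del_t+t^{-1}\sum r_i\del_{r_i}$. Restoring the phase $|y|^2/2t$ reverses this operation for the flat internal variables.

Let $\pi'$ be the model momentum, with internal part $\pi^a$ and with mean part given by $\pi_v$ in the frame. By Lemma \ref{dev}, $\pi$ becomes $(1+\bK)^{-T}(\pi'+i\mathbf q)$, where $\mathbf q=\frac12\nabla\log\mathsf j$. Since $\bK_0$ is nilpotent, $\det(1+\bK)=\det(1+(1-\bK_0)\bK_1)$. So the internal part of $\mathbf q$ is $O(t^{-1-\epsilon})$, and its mean part is $O(1/t)$.

The transformed kinetic energy therefore differs from the flat internal one by the form
\[
\tfrac12\big|(1+\bK)^{-T}(\pi'+i\mathbf q)w\big|^2-\tfrac12|\pi^aw|^2
\]
and by a first order term with the field $(1+\bK)^{-1}\mathbf d$. Let $\mathbf E$ be their sum, with coefficients cut off outside a neighborhood of the support of $\cI u_2$.

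Lemma \ref{dev}(i) implies $|\bK\xi|+|\bK^T\xi|\lesssim[\xi]$, since $[\xi']\lesssim|\xi'|$. Hence every term of the Neumann series which contains $\bK$ is bounded by $C[\xi'][\xi]$. Together with Lemma \ref{dev}(ii), this gives the inequality in \eqref{E}. The structure of $\mathbf E$ follows because $\bK_0=O(t^{-\beta/2})$ only couples the mean part to the internal part, while $\bK_1$ and $\mathbf d$ are $O(t^{-\beta})$.

The potentials inside the cluster are treated by Lemma \ref{dev}(iii). The potentials which do not occur in $H^a$ differ from $W$ by $O(t^{\delta-1-\mu})$. Both errors are $O(t^{-1-\epsilon})$, which is admissible for a packet.

It remains to compare the seminorms. Here $\fd^2\lesssim t^{-\beta}$, so the part of $\cN_2^2$ containing the momenta of the cluster is equivalent to
\begin{equation}\label{N2}
t^{\beta-1}\sum_I\lambda_I^2|p_I(\xi-\bar\xi)|^2+t^{-1}|\bar\xi|^2+t^{-1-\epsilon}|\xi|^2,\qquad\xi=\pi w .
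\end{equation}
The frames $E_i(3)$ differ from our frame by $1+\mathbf o_i$, where $|\mathbf o_i|\lesssim t^{-\beta/2}$ and $|\mathbf o_i-\mathbf o_j|\lesssim|y_{ij}|/t+t^{-\beta}$. This changes each $\lambda_Ip_I$ by $t^{-\beta/2}$ times a slow functional, plus $O(t^{-\beta})$. The contribution to \eqref{N2} is $O(t^{-1}\cQ(\xi)+t^{-1-\beta}|\xi|^2)$, so the two frames give equivalent expressions.

Finally, $(1+\bK)^{-T}$ changes $\xi-\bar\xi$ by $O(t^{-\beta}|\xi|)$ and $\bar\xi$ by $O(t^{-\beta/2}|\xi|)$. These changes, and the term $\mathbf q$, are absorbed by $t^{-1-\epsilon}\|w\|_1^2$. Also $d_{ij}\approx|y_{ij}|$ and $\phi\approx\phi^a$. The equivalence follows.
\end{proof}

\begin{Lem}\label{gauss}
Let $u$ be an $\cN_2'$-packet for $H^a+W+\mathbf E$, or an $\cM$-packet for $H^a+W$. Then $\Gamma_\rho u$ is an $\cN_3$-packet for $H^a+W$. In the first case, if $\lim\|u\|>0$, then $\lim\|\Gamma_\rho u\|>0$ for some $\rho$.
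\end{Lem}

\begin{proof}
Let $\cN$ be the given seminorm, and put $\mathbf E=0$ in the second case. The operator $\Gamma_\rho$ commutes with $H^a$, is a contraction for $\cN$, and satisfies $\del_t\Gamma_\rho=\rho|\pi_v|^2\Gamma_\rho$.

For a smooth function $b(v)$, Schur's test gives
\[
\|D_v^j[b,\Gamma_\rho]D_v^{j'}\|\lesssim\|b\|_{C^3}\,(t/\rho)^{(j+j'-1)/2}\qquad(j,j'\le1).
\]
For $j=j'=0$ only the Lipschitz constant of $b$ is needed. Since $\beta,\mu>1/2+\epsilon$, \eqref{E} yields
\[
[W+\mathbf E,\Gamma_\rho]=O(t^{-1-\epsilon}+\rho^{-1/2}t^{-3/2}),
\]
uniformly for $\rho\le2$. Hence
\begin{equation}\label{gam}
\frac d{dt}\|\Gamma_\rho u\|^2\ge2\rho\|\pi_v\Gamma_\rho u\|^2-2\fg\,\cN(u)-C(t^{-1-\epsilon}+\rho^{-1/2}t^{-3/2})\|u\|_1^2 .
\end{equation}
So $\cN_3(\Gamma_\rho u)\in L^2$. Moreover
\[
(\del_t+iH^a+iW)\Gamma_\rho u=\Gamma_\rho\big(\del_t+i(H^a+W+\mathbf E)\big)u+\rho|\pi_v|^2\Gamma_\rho u+i[W+\mathbf E,\Gamma_\rho]u-i\mathbf E\Gamma_\rho u .
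\]
Each term has the bound required of an $\cN_3$-packet.

In the first case $t^{-1}\|\pi_vu\|^2\in L^1$, so $\|\pi_vu(T)\|\to0$ along a sequence of times $T$. Take $\rho=K/T$. Then $\|(1-\Gamma_\rho)u(T)\|\le K^{1/2}\|\pi_vu(T)\|$. Integrating \eqref{gam} from $T$ gives
\[
\lim\|\Gamma_\rho u\|^2\ge\lim\|u\|^2-CK^{-1/2}-o(1)
\]
as $T\to\infty$ in this sequence. Choose $K$ large, and then $T$ large.
\end{proof}

\begin{proof}[\bf Proof of Proposition \ref{key}]
For $\cJ\psi_t$, apply Proposition \ref{u2}, Lemma \ref{transfer} and the first case of Lemma \ref{gauss}. They also give the nonvanishing, because $\cI$ is isometric.

By Proposition \ref{u2} for $H^a$, the family $G^af(A^a)^2J^ae^{-itH^a}\varphi$ is an $\cM$-packet for $H^a$. Multiplying by $e^{-iS}$, which depends only on $t$ and $v$, gives an $\cM$-packet for $H^a+W$. The second case of Lemma \ref{gauss} then applies. All bounds used for the packet property are homogeneous in $\psi$ or $\varphi$.
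\end{proof}

\end{document}
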